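\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Lam{\Lambda}
\def\lam{\lambda}
\def\eps{\varepsilon}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\newcommand\diam{\operatorname{diam}}
\newcommand\dotprod[2]{\langle #1 , #2 \rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{theorem-gk}{Theorem GK}
\newtheorem*{theorem-s}{Theorem S}

\begin{document}

\title{Separated distances and Erd\H{o}s' diameter problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a set of $n$ points in the plane, whose distinct distances differ by at least one,
has diameter at least $cn$. This answers a question of Erd\H{o}s, and is sharp up to the value
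of the absolute constant $c$.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with finite planar sets whose distances are well separated from each other:
any two of them either coincide or differ by at least one. How small can the diameter of such a
set be, given the number $n$ of its points?

An arithmetic progression on a line has diameter $n-1$. There are also two-dimensional examples.
The distances in the $\sqrt n\times\sqrt n$ integer grid are square roots of integers not
exceeding $2n$. After a dilation by $2\sqrt{2n}$ they become separated, and the diameter is at
most $4n$.

Erd\H{o}s asked whether the diameter is always at least $cn$, and suggested that it may even be
at least $n-1$ for large $n$, see \cite[Problem 100]{blo} and \cite{bra}. Kanold obtained a lower
bound of order $n^{3/4}$ (see \cite{blo}). Brass \cite{bra} proved an asymptotic form of the
conjecture for sets lying in a half-strip, and Solymosi \cite{sol} proved a linear bound for sets
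with integer distances. Infinite well-distributed sets with separated distances were studied by
Iosevich and {\L}aba \cite{il} and by Kolountzakis \cite{kol}.

The question is related to the distinct distances problem \cite{erd}, since the diameter is at
least the number of distinct non-zero distances. Thus the theorem of Guth and Katz \cite{gk}
gives the lower bound $cn/\log n$, which is the best published bound known to us.

However, the question cannot be answered by counting distances. The grid determines only
$O(n/\sqrt{\log n})$ of them, so one has to use the way they are positioned on the line.

Our purpose is to establish the linear bound, with no further assumption on the set.

\section{Results}

We say that a set $P\subset\R^2$ has \emph{separated distances} if any two distinct elements of
\[
\Delta(P):=\{|x-y| : x,y\in P\}
\]
differ by at least $1$. Note that $0\in\Delta(P)$.

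\begin{theorem}\label{thm1}
There is an absolute constant $c>0$ such that every set $P\subset\R^2$ of $n\ge2$ points with
separated distances satisfies $\diam P\ge cn$.
\end{theorem}

The result can also be stated without a hypothesis on the set.

\begin{corollary*}
Any $n\ge4$ points in the unit square determine two distinct non-zero distances which differ by
at most $C/n$, where $C$ is an absolute constant.
\end{corollary*}

Let us outline the proof. If $\diam P$ is much smaller than $n$, then for every $\theta$ the $n^2$
points $x'-e^{i\theta}x$ $(x,x'\in P)$ have many near-collisions. By separation, each of them comes
from two exactly equal distances. Incidence estimates limit the number of these at each scale,
and the difficulty is to sum over the scales without losing a logarithm.

A scale $r$ contributes only if discs of radius $r$ contain about $r$ points of $P$. We show that
there are few such scales. Except at the very top, each of them forces $P$ to have additive
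structure, and additive structure cannot persist through many of them.

\section{Preliminaries}

\subsection{Notation}
We identify the plane with $\C$. The closed disc of radius $r$ about $x$ is denoted $B(x,r)$, and
$B_r:=B(0,r)$. The letters $C,c$ denote positive absolute constants which may change at each
occurrence, and $a\lesssim b$ means $a\le Cb$. For $W\ge3$ we write $W^*$ for a quantity of the
form $\exp(C\log^8W)$.

An \emph{$r$-square} is a half-open dyadic square of side $r$. If $A,V$ are finite sets and
$\emptyset\ne V\subset B_{Cr}$, then by considering disjoint translates of $V$ we see that
\begin{equation}\label{cover}
\#\{r\text{-squares which meet }A\}\lesssim \#(A+V)/\#V .
\end{equation}

An isometry of the plane is called a \emph{motion} if it preserves orientation, and is called
\emph{reversing} otherwise. An isometry $g$ \emph{matches} the pair $(x,x')$ if $g(x)=x'$.

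\subsection{Incidences}
Following Elekes and Sharir \cite{es} and Guth and Katz \cite{gk}, we associate with a pair
$(x,x')$ the line
\[
\Big\{\Big(\frac{x+x'}2+it\,\frac{x'-x}2,\ t\Big):t\in\R\Big\}\subset\C\times\R .
\]
The point $(z,\cot(\varphi/2))$ lies on it if and only if the rotation about $z$ by the angle
$\varphi$ matches $(x,x')$. Two pairs are matched by one translation if and only if their lines
are parallel. Hence $|x-y|=|x'-y'|$ if and only if the lines of $(x,x')$ and $(y,y')$ meet or are
parallel.

\begin{theorem-gk}[\cite{gk}]
Consider $\lam$ lines in $\R^3$, at most $\beta$ of them in any plane. For $j\ge3$, the number of
points lying on at least $j$ lines is
\[
\lesssim \lam^{3/2}j^{-2}+\lam\beta j^{-3}+\lam j^{-1}.
\]
If also at most $\beta$ lines lie in any regulus, then the number of points lying on at least two
lines is $\lesssim\lam^{3/2}+\lam\beta$.
\end{theorem-gk}

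The second part is stated in \cite{gk} for $\beta\lesssim\sqrt\lam$. The general case follows by
removing, one at a time, the planes and reguli which contain more than $\sqrt\lam$ lines.

We also use two consequences from \cite{gk}, for a set $A$ of $m\ge2$ points. There are
$\lesssim m^3/j^2$ motions which match at least $j\ge2$ pairs from $A\times A$. There are
$\lesssim m^3\log m$ solutions of $|x-y|=|x'-y'|$ in $A$. By the Cauchy--Schwarz inequality, the
latter implies that there are $\gtrsim m/\log m$ distinct distances between any two sets of $m$
points.

\begin{lemma}\label{surf}
\emph{(i)} Pairs whose lines lie in one plane are all matched by one reversing isometry.

\emph{(ii)} Suppose that a set of pairs lies in a ball of radius $r$ in $\C^2$, and that their
mutual distances are at least $U$. Then a regulus contains $\lesssim 1+r/U$ of their lines.
\end{lemma}

\begin{proof}
(i) The correspondence $x\mapsto x'$ preserves distances, so it extends to an isometry. If this is
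a motion, then the lines are concurrent or parallel. Since they are coplanar, the points $x$ are
then collinear, and we may compose with the reflection fixing them.

(ii) Each ruling of a regulus is a plane conic in Pl\"ucker coordinates, and $(x,x')$ is an affine
function of these coordinates when they are suitably normalized. So the pairs lie on two curves of
degree at most two. Inside the ball these have $O(1)$ components, of length $\lesssim r$.
\end{proof}

\subsection{Rich motions}
A family of isometries is \emph{parallel} if its members differ by translations. It is
\emph{concurrent} if all its members match one pair $(z,z')$.

The next lemma is a quantitative form of a theorem of Elekes \cite{ele}. It comes from the energy
bound of Petridis, Roche-Newton, Rudnev and Warren \cite{prrw}: if $G$ is a finite set of maps
$z\mapsto az+b$, $a\neq0$, and no complex line in the $(a,b)$-plane contains more than $\mu$ of
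them, then the equation $g^{-1}h=g'^{-1}h'$ has $\lesssim\mu^{1/2}(\#G)^{5/2}$ solutions in $G$.

\begin{lemma}\label{rich}
Let $A,T\subset\C$ have at most $m$ points each, and let $W\ge3$. Suppose that there are at least
$m/W$ motions $g$ with $\#(gA\cap T)\ge m/W$. Then at least $m/W^C$ of them form a parallel or a
concurrent family.
\end{lemma}

\begin{proof}
We may assume that $m\ge4W^2$. Let $G$ consist of $\lceil m/W\rceil$ of the motions. By the
Cauchy--Schwarz inequality, at least $(\#G)^2/(2W^2)$ pairs $g,h\in G$ satisfy
$\#(gA\cap hA\cap T)\ge m/(2W^2)$. For these, $g^{-1}h$ matches at least $m/(2W^2)$ pairs from
$A\times A$, so it takes $\lesssim W^4m$ values. Hence the equation above has
$\gtrsim(\#G)^3/W^9$ solutions, and some line contains $\gtrsim\#G/W^{18}$ elements of $G$. Such
a line is either a parallel or a concurrent family.
\end{proof}

\subsection{Progressions}
A \emph{progression} of rank $d\ge1$ is the image $M$ of a box $\{\nu\in\Z^d:|\nu_i|\le m_i\}$
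under a linear map $\pi:\R^d\to\C$. By $M_k$ we denote the image of the box dilated $k$ times. It
is covered by $k^d$ translates of $M$.

The following is Sanders' theorem \cite[Theorem 1.1]{san}, combined with Ruzsa's covering lemma.
For the latter, and for the Pl\"unnecke--Ruzsa inequality and the Balog--Szemer\'edi--Gowers
theorem, see \cite{tv}.

\begin{theorem-s}
Let $A\subset\C$ be finite and $\#(A+A)\le W\#A$, $W\ge3$. Then there is a progression $M$ of rank
$\lesssim\log^7W$ with $\#M\le W^*\#A$, and a partition of $A$ into at most $W^*$ pieces $A_i$,
such that $A_i-A_i\subset M$.
\end{theorem-s}

We call a progression $M$ of rank $d$ \emph{$Z$-regular} if $d\le\log Z$ and
\[
\#(M_{d+3}\cap B_r)\le Zr,\qquad r\ge1 .
\]
Let $V(r)\subset\R^d$ be the linear span of the points $\nu$ of the box with $|\pi\nu|\le r$. These
spaces increase with $r$, so there are at most $d+1$ different ones.

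\begin{lemma}\label{prog}
Let $M$ be $Z$-regular. Suppose that $1\le r\le R$, $V(r)=V(R)$ and $\#(M\cap B_r)\ge r/Z$. Then

\emph{(i)} $M\cap B_R$ lies within distance $Z^Cr$ of a line through the origin;

\emph{(ii)} if $M\cap B_R$ has an element of modulus at least $\rho\ge dr$, then
$\#(M_{d+2}\cap B_{3\rho})\ge\rho/Z^C$.
\end{lemma}

\begin{proof}
Let $H$ be the convex hull of $M\cap B_R$. Every $z\in H$ is the image of a point of $V(R)$ lying in
the convex hull of the box. Expand this point in a basis of $V(r)$ which consists of points $\nu$
of the box with $|\pi\nu|\le r$, and round the coefficients to integers. This gives an element of
$M_{d+1}$ within distance $dr$ of $z$.

Hence, if $\rho\ge dr$ and $H\cap B_\rho$ contains $J$ points at mutual distances at least $5dr$,
then $M_{d+2}\cap B_{3\rho}$ contains $J$ disjoint translates of $M\cap B_r$, and so at least
$Jr/Z$ points. Taking the $J$ points on a segment we obtain (ii).

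Let $z\in H$ have the maximal modulus $\rho$, and let $w$ be the maximal distance of a point of $H$
from the line $\R z$. If $w\ge Cdr$, then we can take $J\gtrsim\rho w/(dr)^2$. By regularity
$Jr/Z\le3Z\rho$, and therefore $w\lesssim d^2Z^2r$.
\end{proof}

\section{Sets with separated distances}

\subsection{}
Let $P$ have separated distances. Then for $x,x',y,y'\in P$ and $|\omega|=1$,
\begin{equation}\label{exact}
|(y'-x')-\omega(y-x)|<1\quad\Longrightarrow\quad|y-x|=|y'-x'| .
\end{equation}

The first lemma says that the translates of a segment avoid a cone around the perpendicular
direction. It is similar to the use of empty strips in Roth's work \cite{rot} on Heilbronn's
problem.

\begin{lemma}\label{cone}
If $e\ne0$ and $x,\,x+e,\,y,\,y+e\in P$, then
\[
|y-x|\le4\max\{|e|^2,|\dotprod{y-x}{e}|\}.
\]
\end{lemma}

\begin{proof}
Otherwise both numbers $|y-x\pm e|^2-|y-x|^2=|e|^2\pm2\dotprod{y-x}{e}$ are smaller than $|y-x|$ in
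absolute value. Then the distances $|y-x\pm e|$ differ from $|y-x|$ by less than $1$, so both
numbers vanish. Adding them gives $e=0$.
\end{proof}

The translates of a triangle obey a stronger restriction.

\begin{lemma}\label{tri}
Let $e_1,e_2$ be linearly independent over $\R$, of modulus at most $t$. Suppose that $X$, $X+e_1$
and $X+e_2$ are contained in $P$, that $\diam X\le R$, and that distinct points of $X$ are at
distance at least $t$. Then for $\rho\ge1$,
\[
\#\{(x,x')\in X^2:|x-x'|\le\rho\}\lesssim(\rho+R/t)^2 .
\]
\end{lemma}

\begin{proof}
We may assume that $0\in X$. Choose $|\omega|=1$ with $|\omega-1|=1/(4t)$. The points
$x'-\omega x$ which correspond to our pairs lie in $B_{\rho+R/t}$. It is enough to show that
distinct pairs give points at distance at least $1/4$.

Suppose that $|(y'-x')-\omega(y-x)|<1/4$. For $e\in\{0,e_1,e_2\}$ we may apply \eqref{exact} with
$x+e$, $x'+e$ in place of $x,x'$, and obtain $|y-x-e|=|y'-x'-e|$. A point is determined by its
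distances to three non-collinear points, so $y-x=y'-x'$. Then $|1-\omega||y-x|<1/4$, which forces
$y=x$ and $y'=x'$.
\end{proof}

\begin{lemma}\label{circ}
If $r\ge1$ and $(2r+3)^3<\#P$, then a subset of $P$ of diameter at most $r$ has $\lesssim r$
points.
\end{lemma}

\begin{proof}
Suppose that it contains $\lfloor2r\rfloor+3$ points. Their distances from any $y\in P$ take at
most $\lfloor r\rfloor+1$ values, so $y$ is the circumcenter of three of them. Hence
$\#P\le(2r+3)^3$.
\end{proof}

\subsection{}\label{setup}
Suppose that Theorem \ref{thm1} is false. Then there are sets with separated distances for which
$K:=\#P/\diam P$ is as large as we wish. We pass to a subset of at least two points which
maximizes this ratio. Then
\begin{equation}\label{frost}
\#A\le K\max\{\diam A,1\},\qquad A\subset P .
\end{equation}
Let $n:=\#P$, and let $D$ be the least power of two with $D\ge\diam P$. Thus $KD/2\le n\le KD$. Put
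\[
L:=\log n,\qquad U:=\exp(L^{1/30}).
\]
By \cite{gk} we have $K\lesssim L$. From now on $K$, and hence also $n$, exceeds a sufficiently
large absolute constant. We shall arrive at a contradiction in Section \ref{secfin}.

\begin{lemma}\label{reg}
Let $W\ge K$, and let $M$ be a progression of rank $d\lesssim\log^7W$. If a translate of $M$
contains at least $\#M/W^*$ points of $P$, then $M$ is $W^*$-regular.
\end{lemma}

\begin{proof}
Let $A$ be the set of these points. By \eqref{frost} and \eqref{cover}, for dyadic $r\ge1$,
\[
\frac{\#A}{Kr}\lesssim\frac{\#M_{d+4}}{\#(M_{d+3}\cap B_r)}
\le\frac{(d+4)^d\,\#M}{\#(M_{d+3}\cap B_r)} .\qedhere
\]
\end{proof}

\section{Short distances}

\subsection{}
\begin{proposition}\label{short}
Fewer than $n/U$ points of $P$ are within distance $U$ of another point of $P$.
\end{proposition}

\begin{proof}
(i) Suppose not. There are at most $U$ non-zero distances not exceeding $U$. So for one of them,
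$u$, at least $n/U^2$ points $x\in P$ have a neighbor $x^+\in P$ with $|x^+-x|=u$. The motions
\[
g_x(z):=u\,\frac{z-x}{x^+-x}
\]
are distinct, and each of them maps $P$ into the set
\[
\Omega:=\{z:|z|\in\Delta(P),\ |z-u|\in\Delta(P)\},\qquad\#\Omega\lesssim UD .
\]
By Lemma \ref{rich} there is a set $X$ of at least $n/U^C$ points $x$ such that the $g_x$ are
parallel or concurrent. Put $Z:=U^*$, so that $\log Z$ is of order $L^{4/15}$.

\medskip
(ii) We claim that there are a set $P_0\subset P$ with $\#P_0\gtrsim n$, coordinates $(s,h)$ on
$P_0$ which are bi-Lipschitz with absolute constants, a partition of $P_0$ into at most $Z$ pieces,
and numbers $1\le w<R\le n^{1/4}$ with $\log(R/w)\gtrsim L/\log Z$, such that:
\begin{enumerate}
\item[(a)] $|z-z'|^2=(h-h')^2+O((s-s')^2)$ for $z,z'\in P_0$;
\item[(b)] if $z,z'$ are in the same piece and $|z-z'|\le R$, then $|h-h'|\le w$;
\item[(c)] for dyadic $\ell\in[w,R]$, the set $P_0$ meets at most $Z^Cn/\ell$ of the
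$\ell$-squares of the $(s,h)$-plane.
\end{enumerate}

Suppose first that the $g_x$ are parallel. Then $e:=x^+-x$ does not depend on $x\in X$, and
$\#(P-X)\le\#\Omega$. By the Pl\"unnecke--Ruzsa inequality, $\#(P+P)\le U^Cn$. Let $M$ and the
pieces be given by Theorem S, and let $P_0:=P$. By Lemma \ref{reg}, $M$ is $Z$-regular.

Let $U\le r\le D$. By Lemma \ref{cone}, a strip of width $r$ perpendicular to $e$ meets $X$ in a set
of diameter at most $4Ur$. So $X$ meets $\lesssim UD/r$ of the $r$-squares, and some piece has at
least $r/Z^C$ points in one of them. Hence
\[
\#(M\cap B_{2r})\ge r/Z^C,\qquad U\le r\le D .
\]
There are $2U\le r<R\le n^{1/4}$ with $V(r)=V(R)$ and $\log(R/r)\gtrsim L/\log Z$. Take Cartesian
coordinates with the $s$-axis along the line from Lemma \ref{prog}(i), and $w:=Z^Cr$. Then (a) and
(b) hold, and (c) follows by applying \eqref{cover} to each piece, with $V=M\cap B_{2\ell}$.

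Suppose now that all the $g_x$ match a pair $(z_0,z_0')$. A point $y\in P$, $y\ne z_0$, has $\#X$
distinct images in $\Omega$, on the circle of radius $|y-z_0|$ about $z_0'$. Hence $P$ lies on at
most $U^C$ circles about $z_0$, which will be the pieces. By \eqref{frost}, at most $2n/5$ points
lie in $B(z_0,D/10)$. So there is a set $P_0$ of $\gtrsim n$ points in a sector of angle $1$ of an
annulus $\varrho\le|z-z_0|<2\varrho$, where $\varrho\ge D/10$. Take $h=|z-z_0|$,
$s=\varrho\arg(z-z_0)$, $w=1$ and $R=n^{1/4}$. Then (a)--(c) hold, and the claim is proved.

\medskip
(iii) Let $Y$ be a power of two of size $Z^{C_1}$, where $C_1$ is a large constant. Choose a random
point of $P_0$, and consider the conditional entropy of its piece, given the $\ell$-square which
contains it. This is a non-decreasing function of $\ell$, with values in $[0,\log Z]$. Since
$(\log Z)^3=o(L)$, we can find $\ell$ with $Yw\le\ell\le R/(CY)$ such that the entropy increases by
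at most $1/50$ between $\ell$ and $Y\ell$.

Call an $\ell$-square \emph{good} if the distribution of the pieces in it is at total variation
distance less than $1/2$ from their distribution in the $Y\ell$-square containing it. By Pinsker's
inequality, the good squares contain at least $4/5$ of $P_0$. Two good squares in the same
$Y\ell$-square meet a common piece. By (b), they lie in the same row or in adjacent rows.

\medskip
(iv) Call an $\ell$-square \emph{heavy} if it contains at least $\ell/Z^C$ points of $P_0$. By (c),
for a suitable $C$ independent of $C_1$, the heavy squares contain at least $4/5$ of $P_0$.

Suppose that two heavy squares in the same column are at least $Y$ rows apart. In each of them
choose $m\ge\ell/Z^C$ points from a single piece. By (a) and (b), the distances between these two
sets lie in an interval of length $\lesssim w+\ell/Y\lesssim\ell/Y$. So there are
$\lesssim\ell/Y$ distinct ones. But there are $\gtrsim m/L$ of them, which is impossible if $C_1$
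is large enough.

It follows that every column contains $O(1)$ squares which are both good and heavy. Each of them
has $\lesssim\ell$ points by Lemma \ref{circ}, and there are $\lesssim D/\ell$ columns. Hence
$n\lesssim D$, contrary to $K$ being large.
\end{proof}

\subsection{}
We now delete from $P$ the points described in Proposition \ref{short}, and keep the values of
$n,D,K,L,U$. Thus $\#P\ge n/2$, the estimate \eqref{frost} remains valid, and
\begin{equation}\label{sep}
|x-y|>U,\qquad x,y\in P,\ x\ne y .
\end{equation}
Below, the parameter $W$ is at most a fixed power of $L$. So $W^*$ is smaller than any fixed power
of $U$.

\section{Additive structure}

\subsection{}
We first show that a part of $P$ which lies locally in a progression cannot be dense at two scales
whose ratio is large.

\begin{lemma}\label{two}
Let $K\le Z\le\exp((\log L)^9)$, and let $M$ be a $Z$-regular progression. Let $\rho$ be dyadic,
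$\sqrt U\le\rho\le R\le U\rho$. Suppose that $A\subset P$, $\diam A\lesssim R$, $\#A\ge R/Z$, and
that every $\rho$-square $q$ which meets $A$ satisfies
\[
\#(A\cap q)\ge\rho/Z,\qquad(A\cap q)-(A\cap q)\subset M .
\]
Then $R\le Z^C\rho$.
\end{lemma}

\begin{proof}
(i) Put $f(t):=\#(M\cap B_t)$. Then $f(1)\le Z$ and $f(2\rho)\ge\rho/Z$. Let $t\ge2$ be the least
power of two with $f(t)\ge C_2Z^2$, where $C_2$ is a large constant. Split the box of $M$ into its
$2^d\le Z$ orthants, and $B_{\mu t}$ into $\lesssim\mu^2$ sets of diameter at most $t/2$. Taking
differences within each part gives
\begin{equation}\label{growth}
f(\mu t)\lesssim\mu^2Zf(t/2)\lesssim\mu^2Z^3,\qquad\mu\ge1 .
\end{equation}
With $\mu=2\rho/t$ this yields $t\lesssim Z^2\sqrt\rho$.

By \eqref{cover} and regularity, $A\cap q$ meets $\lesssim Z\rho/f(t)$ of the $t$-squares. If $C_2$
is large, this is at most $\#(A\cap q)/2$. So half of the points of $A$ share a $t$-square with
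another point of $A$. By \eqref{growth} there is a vector $e$, $U<|e|\le2t$, such that the set
$X:=\{x\in A:x+e\in A\}$ has $\gtrsim R/Z^4$ points.

\medskip
(ii) By \eqref{frost}, $A$ meets $\lesssim Z^2R/\rho$ of the $\rho$-squares. So half of $X$ lies in
squares $q$ with $\#(X\cap q)\gtrsim\rho/Z^6$. Fix such a $q$, and let $\mu:=C_3Z^9$ with $C_3$
large.

Cut $q$ into $\lesssim\rho/|e|$ strips of width $|e|$ perpendicular to $e$, and cut each strip into
rectangles of length $\mu|e|$. By Lemma \ref{cone}, each strip meets $X$ in a set of diameter at
most $4|e|^2$. Since $\mu\le|e|$, the set $X\cap q$ meets $\lesssim\rho/\mu$ rectangles. Hence half
of its points lie in rectangles which contain $\gtrsim C_3Z^3$ points of $X\cap q$.

Only $\lesssim Z^3$ points of $A\cap q$ are within distance $2|e|$ of a given one, by
\eqref{growth}. So each of the points $x$ just found has a companion $y\in X\cap q$ in its rectangle
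with $|y-x|>2|e|$. The vector $y-x$ is not parallel to $e$, and belongs to $M\cap B_{t'}$, where
$t':=4\mu t\le\rho$.

\medskip
(iii) We have $f(t')\le Z^C$. So one vector $e'=y-x$ serves at least $R/Z^C$ points $x$. For the
same reason, we may choose among them a set $X'$ of at least $R/Z^C$ points at mutual distances at
least $t'$. By the Cauchy--Schwarz inequality, at least $R\rho/Z^C$ pairs from $X'$ lie in a common
$\rho$-square. On the other hand $R/t'\le R/U\le\rho$, so Lemma \ref{tri} bounds the number of these
pairs by $C\rho^2$.
\end{proof}

\subsection{}
The next lemma produces progressions from isometries which match many pairs.

\begin{lemma}\label{struct}
Let $W\ge K$, and let $U\le\sigma\le R$ be dyadic. Let $A,T\subset P$, where $\diam A\lesssim R$ and
$A$ meets at most $WR/\sigma$ of the $\sigma$-squares. Let $v\in\C$. Suppose that there are at least
$\sigma/W$ isometries $g$, each with a set $A_g\subset A$, such that
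\[
\#A_g\ge R/W,\qquad g(A_g)\subset T,\qquad|g(x)-x-v|\lesssim\sigma\quad(x\in A_g).
\]
Then there are a $W^*$-regular progression $M$ and a set $A'\subset T$, such that $\#A'\ge R/W^*$
and $(A'\cap q)-(A'\cap q)\subset M$ for every $\sigma$-square $q$.
\end{lemma}

\begin{proof}
Keep $\lceil\sigma/(2W)\rceil$ of the isometries, all of the same orientation. By averaging and
\eqref{frost}, there is a $\sigma$-square $q$ such that at least $\sigma/W^C$ of them satisfy
$\#(A_g\cap q)\ge\sigma/W^C$. The sets $g(A_g\cap q)$ lie in a subset $T_0$ of $P$ of diameter
$\lesssim\sigma$. Apply Lemma \ref{rich} to $A\cap q$ and $T_0$, after reflecting $A\cap q$ if the
isometries are reversing. We obtain a parallel or concurrent family of at least $\sigma/W^C$
isometries.

Suppose that they all match a pair $(z,z')$. Then some $x\ne z$ has at least $\sigma/W^C$ distinct
images in $T_0$. They lie on one circle about $z'$, which contradicts \eqref{sep}.

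So the family is $\{g_0+b:b\in S\}$, where $\sigma/W^C\le\#S\le\sigma$. At least $\sigma^2/W^C$
pairs $(x,b)\in g_0(A\cap q)\times S$ satisfy $x+b\in T_0$. By two applications of the
Cauchy--Schwarz inequality, the equation $b_1+b_2=b_3+b_4$ has at least $\sigma^3/W^C$ solutions in
$S$. The Balog--Szemer\'edi--Gowers theorem and Theorem S now give a progression $M$ of rank
$\lesssim\log^7W$ and a set $S_1\subset S$, such that
\[
\#S_1\ge\sigma/W^*,\qquad S_1-S_1\subset M,\qquad\#M\le W^*\sigma .
\]

For $x\in A$ put $F_x:=\{g_0(x)+b:b\in S_1,\ x\in A_{g_0+b}\}\subset T$. Since $\#A\lesssim WR$,
there are $\gtrsim R/W$ points $x$ with $\#F_x\ge\sigma/W^*$. In particular $M$ is $W^*$-regular, by
Lemma \ref{reg}. By \eqref{frost} we may select $\gtrsim R/(W^2\sigma)$ of these points, so far
apart that no $\sigma$-square meets two of the sets $F_x$. Let $A'$ be the union of the selected
sets.
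\end{proof}

\section{Small scales}

\subsection{}
By a \emph{scale} we shall mean a power of two $r$ with $U\le r\le D$. A scale is \emph{small} if
$r\le DL^{-200}$, and is \emph{large} otherwise.

\begin{lemma}\label{clus}
Let $W\ge K$, let $R$ be a scale, and let $m=\lceil R/(2W^2)\rceil$. Let $A_1,\dots,A_k\subset P$ be
disjoint sets of $m$ points, each of diameter at most $2R$, where $k\ge W^{18}L^2$. Then for some
$i$ there are at least $R/W^C$ isometries, each matching at least $R/W^C$ pairs from
$A_i\times A_i$.
\end{lemma}

\begin{proof}
Consider the $\lam=km^2$ lines of the pairs in $\bigcup_i(A_i\times A_i)$. For $i\ne i'$ there are
$\lesssim W^2m$ distinct distances between $A_i$ and $A_{i'}$. Hence the number $H$ of pairs of
distinct lines which meet or are parallel satisfies
\[
H\gtrsim k^2m^3/W^2 .
\]
An isometry matches at most $km$ of our pairs, so by Lemma \ref{surf} a plane contains at most $km$
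lines. Put $\beta:=km/W^9$ and $j:=W^3$. By Lemma \ref{surf} and \eqref{sep}, a regulus contains at
most $\beta$ lines. Call an isometry \emph{rich} if it matches more than $\beta$ pairs.

Parallel classes of at most $\beta$ lines contribute at most $\lam\beta$ to $H$. By Theorem GK, the
points lying on at least $j$ and at most $\beta$ lines contribute
\[
\lesssim\lam^{3/2}L+\lam km/j+\lam\beta .
\]

To treat the points lying on fewer than $j$ lines, remove one at a time the planes which contain
more than $\beta$ of the remaining lines, together with these lines. At most $\lam/\beta$ planes are
removed. A line meets a plane not containing it at most once. So the pairs with one line in a
removed plane and the other outside this plane contribute $\lesssim\lam^2j/\beta$. By Theorem GK,
the pairs of remaining lines contribute $\lesssim j^2(\lam^{3/2}+\lam\beta)$.

All the contributions listed are $\lesssim k^2m^3/W^3$, so together they are less than $H/2$. Any
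other pair of lines belongs to a rich motion, or lies in a removed plane and so belongs to a rich
reversing isometry. One isometry accounts for at most $(km)^2$ pairs of lines. Hence there are
$\gtrsim m/W^2$ rich isometries. Each of them matches at most $m$ pairs from each $A_i\times A_i$,
and the lemma follows by averaging over $i$.
\end{proof}

\subsection{}
An $r$-square is called \emph{$W$-dense} if $r$ is a small scale and the square contains at least
$r/W$ points of $P$.

\begin{proposition}\label{small}
Let $K\le W\le L^{10}$, and let $E_W$ be the set of points of $P$ which lie in more than
$\log^{17}W$ squares that are $W$-dense. Then $\#E_W\le n/W$.
\end{proposition}

\begin{proof}
(i) Suppose not. The maximal $W$-dense squares are disjoint and cover $E_W$. Those in which $E_W$
makes up at least a $1/(2W)$ fraction of $P$ contain at least $n/(2W)$ points. By \eqref{frost},
for some small scale $R$ there are $\gtrsim D/(WLR)$ such squares of side $R$, and this is more than
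$W^{18}L^2$. Each of them contains at least $R/(2W^2)$ points of $E_W$.

Apply Lemma \ref{clus}, and then Lemma \ref{struct} with $\sigma=R$. We obtain a maximal $W$-dense
$R$-square $q$, a set $A'\subset E_W\cap q$ and a $Z$-regular progression $M$, where $Z=W^*$, such
that $\#A'\ge R/Z$ and $A'-A'\subset M$.

\medskip
(ii) Starting from $q$, pass repeatedly to a dyadic child in which the proportion of $A'$ in $P$ is
no smaller than in the parent. This leads to a point $x\in A'$ such that
$\#(A'\cap q')\ge\#(P\cap q')/Z^C$ for every dyadic square $q'\subset q$ containing $x$. Since
$x\in E_W$, there are more than $\log^{17}W$ scales $r\le R$ with
\begin{equation}\label{dense}
\#(M\cap B_{2r})\ge r/Z^C .
\end{equation}

Let $Y$ be a power of two of size $Z^{C_4}$, where $C_4$ is large. If $d$ is the rank of $M$, then
$(d+1)\log Y\lesssim\log^{16}W$. So two of these scales satisfy $r_2\ge Y^2r_1$ and
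$V(2r_1)=V(2r_2)$. By \eqref{dense} for $r_2$ and by regularity, $M\cap B_{2r_2}$ has an element of
modulus at least $Yr_1$. Lemma \ref{prog}(ii) then gives
\begin{equation}\label{dense2}
\#(M_{d+2}\cap B_{3Yr_1})\ge Yr_1/Z^C .
\end{equation}
Here and below $C$ does not depend on $C_4$.

\medskip
(iii) By \eqref{cover}, \eqref{dense}, \eqref{dense2} and regularity, for each of the two values
$r=r_1$ and $r=Yr_1$ the set $A'$ meets at most $Z^CR/r$ of the $r$-squares. We may therefore
discard the $r_1$-squares containing fewer than $r_1/Z^C$ points of $A'$, and still keep half of
$A'$. Some $Yr_1$-square contains at least $Yr_1/Z^C$ of the remaining points. Lemma \ref{two},
applied to these points with $\rho=r_1$, yields $Y\le Z^C$. This is false if $C_4$ is large.
\end{proof}

\subsection{}
Let $P_1$ be obtained from $P$ by deleting the sets $E_W$ for all dyadic $W\in[K,L^{10}]$. Then
$\#P_1\ge n/4$. For a scale $r$ and $x\in P_1$, define
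\[
k_r(x):=\frac{\#(P_1\cap B(x,4r))}r,\qquad
a_r:=\frac1{n\sqrt r}\sum_q\#(P_1\cap q)^{3/2},
\]
where $q$ runs over the $r$-squares. Comparing neighboring squares and using \eqref{frost}, we get
\begin{equation}\label{kr}
\sum_{x\in P_1}\sqrt{k_r(x)}\lesssim na_r,\qquad a_r\lesssim\sqrt K .
\end{equation}
Note that $na_r$ is the sum, over $x\in P_1$, of $(\#(P_1\cap q)/r)^{1/2}$, where $q$ is the
$r$-square containing $x$. For each $x$ we group the small scales by the size of this quantity.
Proposition \ref{small} then gives
\begin{equation}\label{smallsum}
\sum_{r\text{ small}}a_r\lesssim\sqrt K\log^{17}K+\sum_{W\text{ dyadic}}\frac{\log^{17}W}{\sqrt W}+L^{-4}
\lesssim\sqrt K\log^{17}K .
\end{equation}

\section{Large scales}

\subsection{}
We come to the counting of near-collisions. Let $\eps\in[L^{-200},1]$ be a power of two. For a scale
$r$, an \emph{$r$-cell} is a set of pairs of the form
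\[
\{(x,x'):|x-a|\le2r,\ |x'-x-b|\le3\eps r\},\qquad a\in r\Z^2,\ b\in\eps r\Z^2 .
\]
Every pair lies in $O(1)$ of the $r$-cells.

\begin{lemma}\label{count}
Let $F\subset P_1$ be such that $\sum_r\sqrt{k_r(x)}\le W$ for all $x\in F$. Let
$\Lam\subset F\times F$ consist of pairs with $|x'-x|\le2\eps D$. Suppose that for every scale $r$,
no reversing isometry matches more than $\delta r$ pairs of $\Lam$ from one $r$-cell, where
$\delta\le4K$. Then
\[
\#\Lam\lesssim(\eps D)^2\Big(1+\frac\eta\eps\Big)\log\Big(2+\frac\eta\eps\Big),
\qquad\eta:=W(\sqrt{K\eps}+\sqrt\delta).
\]
\end{lemma}

\begin{proof}
(i) We may assume that $0\in P$. At time $\theta\in[0,\eps]$, place the pair $(x,x')\in\Lam$ at the
point $x'-e^{i\theta}x$. Two distinct pairs are \emph{mates} at time $\theta$ if their positions are
at distance less than $1$.

All the positions lie in $B_{3\eps D}$. Put $\tau:=c\,\#\Lam/(\eps D)^2$ with $c$ small. We may
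assume that $\tau\ge1$. Dividing the disc into squares of side $1/2$, we see that at each time at
least half of the pairs have at least $\tau$ mates.

Let $(x,x')$ and $(y,y')$ be mates at time $\theta$. By \eqref{exact} they are matched by one motion
$g$, and by \eqref{sep} there is a scale $r$ with $r/2<|y-x|\le r$. The linear part of $g$ is within
$2/r$ of $e^{i\theta}$. This confines $\theta$ to a set of measure $\lesssim1/r$, which depends only
on $g$ and $r$. Moreover,
\[
|(y'-y)-(x'-x)|\le1+\eps r\le2\eps r,
\]
so the two pairs lie in a common $r$-cell.

\medskip
(ii) Fix an $r$-cell. Let $\lam$ be the number of pairs of $\Lam$ in it, and let $\beta$ be the
largest number of their lines in a plane or a regulus. If $(x,x')$ is any of these pairs, then by
\eqref{frost} and Lemma \ref{surf},
\[
\lam\lesssim rk_r(x)\cdot K\eps r,\qquad
\beta\lesssim r\min\{\delta,k_r(x)\}+r/U\le r\sqrt{\delta k_r(x)}+r/U .
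\]
Summing over all scales and all cells we obtain
\begin{equation}\label{cells}
\sum\frac{\lam(\sqrt\lam+\beta)}r\lesssim\Big(\eta+\frac LU\Big)\#\Lam,\qquad
\sum\frac\lam r\lesssim\frac{\#\Lam}U .
\end{equation}
Let $\nu(g)$ be the number of pairs of $\Lam$ in the cell which are matched by the motion $g$. By
Theorem GK, and a trivial bound for translations, for $j\ge2$ there are
$\lesssim\lam(\sqrt\lam+\beta)j^{-2}+\lam j^{-1}$ motions with $\nu(g)\ge j$. Hence
\begin{align}
\sum_{\nu(g)\ge j}\nu(g)&\lesssim\lam(\sqrt\lam+\beta)/j+\lam L,\label{high}\\
\sum_{2\le\nu(g)<j}\nu(g)^2&\lesssim\lam(\sqrt\lam+\beta)\log j+\lam j .\label{low}
\end{align}

\medskip
(iii) Take $j:=2+\lceil C\eta/\eps\rceil$ with $C$ large, which is at most a fixed power of $L$.
Consider the elements of $\Lam\times[0,\eps]$ which have a mate for which, in the cell found in (i),
$\nu(g)\ge j$. By \eqref{cells} and \eqref{high}, they form a set of measure at most
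$\eps\#\Lam/4$.

So on a set of measure at least $\eps\#\Lam/4$ there are at least $\tau$ mates, all with
$\nu(g)<j$. By \eqref{cells} and \eqref{low},
\[
\tau\eps\,\#\Lam\lesssim(\eta\log j+\eps)\,\#\Lam ,
\]
which proves the lemma.
\end{proof}

\subsection{}
We apply this lemma with a small $\eps$, that is, to motions close to the identity.

\begin{proposition}\label{large}
If $\rho=2^{-N}D$ is a large scale and $N\ge\log^9K$, then $a_\rho\le N^{-2}$.
\end{proposition}

\begin{proof}
(i) Suppose not, and take the largest $N$ for which the assertion fails. Put $\eps:=2^{-N}$ and
$W:=K^2N^4$. Since $N\ge\log^9K$, we have $\log^8W=o(N)$ as $K\to\infty$. Thus
\begin{equation}\label{room}
2^N>W^* .
\end{equation}

By \eqref{kr}, \eqref{smallsum} and the choice of $N$, we have $\sum_ra_r\lesssim\sqrt KN^2$. So
only $\lesssim nK^{-3/2}N^{-2}$ points of $P_1$ have $\sum_r\sqrt{k_r(x)}>W$. On the other hand, as
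$a_\rho>N^{-2}$, there are $\gtrsim nK^{-1/2}N^{-2}$ points of $P_1$ lying in $\rho$-squares which
contain at least $\rho/(4N^4)$ points of $P_1$.

We delete the former points from the latter, and then drop the squares which have lost more than
half of their points. This leaves a set $F$ such that $\#F\ge D/W$, every $\rho$-square meeting $F$
contains at least $\rho/W$ of its points, and $\sum_r\sqrt{k_r(x)}\le W$ on $F$.

Let $\Lam$ be the set of pairs from $F\times F$ which lie in a common $\rho$-square. Then
\[
\#\Lam\ge\#F\cdot\rho/W\ge D\rho/W^2 .
\]

\medskip
(ii) Put $\delta:=W^{-10}$. Call a reversing isometry \emph{rich} in an $r$-cell if it matches more
than $\delta r$ pairs of $\Lam$ from this cell, and call all these pairs \emph{marked}. Lemma
\ref{count} applies to the unmarked pairs, with $\eta\lesssim W^{-4}$ by \eqref{room}. So their
number is $\lesssim D\rho N(2^{-N}+W^{-4})$. Hence at least half of the pairs in $\Lam$ are marked.

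\medskip
(iii) For a scale $r$ put $\sigma:=\min\{r,\rho\}$. We group the $r$-cells into \emph{blocks}: a
cell with parameters $(a,b)$ is assigned to the block $(a,v)$, where $v$ is a point of $\sigma\Z^2$
nearest to $b$. A block is \emph{active} if some isometry is rich in one of its cells.

To each active block there correspond at least $r\sigma/W^C$ pairs $(x,x')\in F\times F$ with
\[
|x-a|\le2r,\qquad|x'-x-v|\lesssim\sigma,\qquad|x'-x|\lesssim\rho,\qquad k_r(x)\ge\delta .
\]
Indeed, let $g$ be rich in one of its cells, and let $A_g$ be the set of first components of the
matched pairs. If $r\le\rho$, take all the pairs in $A_g\times g(A_g)$. If $r>\rho$, take all the
pairs of $\Lam$ with first component in $A_g$.

There are $\lesssim K\rho\,\#F\le W^2\#\Lam$ pairs in $F\times F$ with $|x'-x|\lesssim\rho$. Each of
them corresponds to $O(1)$ blocks of a given scale, and $k_r(x)\ge\delta$ holds for at most $W^6$
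scales. Therefore
\[
\sum_{\text{active blocks}}r\sigma\le W^C\#\Lam .
\]
By (ii), there is a block whose cells mark at least $r\sigma/W^C$ pairs. One isometry matches
$\lesssim Kr$ of them. So at least $\sigma/W^C$ distinct isometries are rich in cells of this block.

\medskip
(iv) Let $g$ be one of these isometries, and let $A_g$ be as above. The component of $g(x)-x$ normal
to the axis of $g$ is, up to sign, twice the signed distance of $x$ from the axis. On $A_g$ the
vector $g(x)-x$ varies by at most $6\eps r$. So $A_g$, and also $g(A_g)$, lies in a strip of width
$3\eps r$. Thus $g(A_g)$ meets $\lesssim1/\eps$ of the $\eps r$-squares.

Let $T$ be the set of points of $F\cap B(a+v,6r)$ which lie in $\eps r$-squares containing at least
$c\delta\eps r$ points of $F$. If $c$ is small, then half of $g(A_g)$ lies in $T$. By \eqref{frost},
$T$ meets at most $W^C/\eps$ of the $\eps r$-squares.

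The set $A:=F\cap B(a,2r)$ meets at most $W^Cr/\sigma$ of the $\sigma$-squares. So Lemma
\ref{struct} applies with $R=r$. It gives a $W^*$-regular progression $M$ and a set $A'\subset T$
of at least $r/W^*$ points. Since $\eps r\le\sigma$, the differences of points of $A'$ in any
$\eps r$-square belong to $M$.

We may discard the $\eps r$-squares containing fewer than $\eps r/W^*$ points of $A'$, and keep half
of $A'$. Now $\eps r\ge\sqrt U$ and $1/\eps\le U$, so Lemma \ref{two} gives $r\le W^*\eps r$. This
contradicts \eqref{room}.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{secfin}

\begin{proof}[Proof of Theorem \ref{thm1}]
We continue under the assumptions of Section \ref{setup}. For the scales $2^{-N}D$ with
$N<\log^9K$ we use the bound $a_r\lesssim\sqrt K$. Together with \eqref{smallsum} and Proposition
\ref{large}, this gives
\[
\sum_ra_r\lesssim\sqrt K\log^{17}K .
\]
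By \eqref{kr}, there is a set $F\subset P_1$ of at least $n/8$ points on which
$\sum_r\sqrt{k_r(x)}\le W$, where $W:=C\sqrt K\log^{17}K$.

Apply Lemma \ref{count} with $\Lam=F\times F$, $\eps=1$ and $\delta=4K$. The condition on reversing
isometries holds by \eqref{frost}, and $\eta\lesssim K\log^{17}K$. We obtain
\[
K^2D^2\lesssim n^2\lesssim D^2K\log^{18}K .
\]
This is impossible for large $K$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of the Corollary]
Four or more points determine at least two non-zero distances. Dilate the set so that the smallest
gap between its distinct non-zero distances is $1$. We have to show that then the diameter is
$\gtrsim n$.

If all the non-zero distances are at least $1$, this is Theorem \ref{thm1}. Otherwise, take points
with $0<|x-x'|<1$. The distances from any other point to $x$ and to $x'$ differ by less than $1$, so
they are equal. Thus $n-2$ points lie on a line. They determine at least $n-3$ distinct non-zero
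distances, and the diameter is at least $\max\{n-4,1\}$.
\end{proof}

\section{Remarks}

1. The proof gives a very small constant $c$. The more precise conjecture, that the diameter is at
least $n-1$ for all large $n$, remains open.

2. In $\R^d$, $d\ge3$, a dilated grid of $n$ points has separated distances and diameter
$O(n^{2/d})$. The matching lower bound follows from the bound $c_dn^{2/d}$ for the number of distinct
distances, given in the recent preprint \cite{oai}. The plane is different, since there the minimal
number of distances is of smaller order than the minimal diameter.

3. It would be interesting to describe the sets with separated distances and diameter $O(n)$.
Besides progressions and grids, they include equally spaced points on a short arc of a circle.

\end{document}
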